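# Sharp Interface Limit for a Navier–Stokes/Allen–Cahn System with High-Dimensional Wells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a vector-valued Allen–Cahn equation whose potential vanishes on two compact manifolds, both by itself and coupled to the Navier–Stokes equations, on a torus of any dimension. The transition profiles between the wells are assumed to form a stable and nondegenerate family. No symmetry or explicit form of the potential is required. For well-prepared data we prove convergence with rates to a convective mean curvature flow, harmonic map heat flows in the two phases, and a two-phase Navier–Stokes flow with surface tension, for as long as this limit is smooth. This solves the Keller–Rubinstein–Sternberg problem for such potentials, with and without flow. The proof removes the translation part of the error by a linear ansatz, which leads to a spectral estimate for general potentials.

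## 1. Introduction and Main Result

In many phase transitions the pure phases have an internal structure, such as the director of a liquid crystal or the orientation of a grain. Diffuse interface models describe this by a vector-valued order parameter and a potential whose wells are manifolds. When the thickness $\varepsilon$ of the transition layer tends to zero, one expects a moving interface together with a map into a well on each side of it. Rubinstein, Sternberg and Keller [21, 22] derived such limits formally in 1989. Their rigorous justification is known as the Keller–Rubinstein–Sternberg problem.

We consider the following system in $\mathbb T^n\times(0,T_0)$, $n\ge2$:

$$\partial_tv_\varepsilon+v_\varepsilon\cdot\nabla v_\varepsilon-\nu\Delta v_\varepsilon+\nabla p_\varepsilon=-\lambda\varepsilon\operatorname{div}(\nabla c_\varepsilon\odot\nabla c_\varepsilon),\tag{1.1}$$
$$\operatorname{div}v_\varepsilon=0,\tag{1.2}$$
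$$\partial_tc_\varepsilon+v_\varepsilon\cdot\nabla c_\varepsilon=\Delta c_\varepsilon-\varepsilon^{-2}\nabla F(c_\varepsilon).\tag{1.3}$$

Here $c_\varepsilon$ takes values in $\mathbb R^k$, $(\nabla a\odot\nabla b)_{ij}=\partial_ia\cdot\partial_jb$, $\nu>0$ and $\lambda\ge0$. The case $\lambda=0$, $v_\varepsilon=0$ is the equation of [21, 22]. We make three assumptions on $F\in C^\infty(\mathbb R^k)$.

**(A1)** $F$ and $\nabla F$ vanish on two disjoint closed submanifolds $\mathcal N^\pm\subset\mathbb R^k$, and $\nabla^2F$ is positive definite on their normal spaces. The dimensions of $\mathcal N^\pm$ are arbitrary.

**(A2)** There are a closed connected submanifold $\mathcal M\subset\mathcal N^+\times\mathcal N^-$ and a smooth map $\theta\colon\mathbb R\times\mathcal M\to\mathbb R^k$ such that, for $m=(m^+,m^-)\in\mathcal M$,
$$\theta''=\nabla F(\theta),\qquad\theta(\rho,m)\to m^\pm\quad\text{as }\rho\to\pm\infty.$$
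Primes denote derivatives in $\rho$. The convergence is exponential, together with all derivatives in $(\rho,m)$.

**(A3)** For every $m$ the operator $L_m=-\partial_\rho^2+\nabla^2F(\theta)$ is nonnegative, and its bounded null functions are exactly the elements of
$$\mathcal K_m=\{Z\theta'+\partial_m\theta\,\xi:\ Z\in\mathbb R,\ \xi\in T_m\mathcal M\}.$$

Nonnegativity is automatic for connections of minimal action. The second part of (A3) is the Morse–Bott condition for the family $\theta$. The number $\sigma=\int_{\mathbb R}|\theta'|^2d\rho$ does not depend on $m$, see Section 2.2.

The limit system is posed in two domains $\Omega^\pm(t)$ separated by a hypersurface $\Gamma_t$:

$$\partial_tv^\pm+v^\pm\cdot\nabla v^\pm-\nu\Delta v^\pm+\nabla p^\pm=0,\quad\operatorname{div}v^\pm=0\quad\text{in }\Omega^\pm(t),\tag{1.4}$$
$$[v^\pm]=0,\qquad[\nu\partial_{\mathbf n}v^\pm-p^\pm\mathbf n]=-\lambda\sigma H\mathbf n\quad\text{on }\Gamma_t,\tag{1.5}$$
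$$V-v^\pm\cdot\mathbf n=H\quad\text{on }\Gamma_t,\tag{1.6}$$
$$c^\pm\in\mathcal N^\pm,\qquad\partial_tc^\pm+v^\pm\cdot\nabla c^\pm-\Delta c^\pm\perp T_{c^\pm}\mathcal N^\pm\quad\text{in }\Omega^\pm(t),\tag{1.7}$$
$$m:=(c^+,c^-)\in\mathcal M,\qquad(\partial_{\mathbf n}c^+,-\partial_{\mathbf n}c^-)\perp T_m\mathcal M\quad\text{on }\Gamma_t.\tag{1.8}$$

The normal $\mathbf n$ points into $\Omega^+(t)$, $V$ and $H$ are the corresponding normal velocity and mean curvature, and $[f]=f^+-f^-$. Since $\nu$ is constant, (1.5) is the Young–Laplace law. Equation (1.7) is the convective harmonic map heat flow.

Let us recall what is known. For scalar order parameters, de Mottoni and Schatzman [9] proved convergence by combining approximate solutions with a spectral estimate; see also Chen [8] and Alikakos, Bates and Chen [6]. For manifold wells, Bronsard and Stoth [7] treated a radially symmetric problem. Lin, Pan and Wang [17] solved the static problem for potentials depending on the distance to the wells, and Lin and Wang [18] studied the limiting harmonic maps.

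The method of [9] has been carried out for three particular potentials: the Landau–de Gennes potential by Fei, Wang, Zhang and Zhang [13], the potential $\frac14|AA^T-I|^2$ by Fei, Lin, Wang and Zhang [11], and a radial potential by Dong and Wang [10]. These proofs use the explicit form of the linearized operator. Relative entropy methods give convergence in weaker norms for the Landau–de Gennes potential (Laux and Liu [16]) and for distance potentials (Liu [20]). See also [24] for the matrix-valued equation.

With a fluid, the scalar case is covered by Abels and Liu [3], Abels and Fei [1], Hensel and Liu [14], and Abels, Fei, Liu and Moser [2]. For liquid crystals there are the formal analysis [12] and a relative entropy result of Su [23]. The introduction of [2] lists both the Keller–Rubinstein–Sternberg problem for general potentials and its hydrodynamic version as open.

We prove the following.

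**Theorem 1.1.** *Assume (A1)–(A3), and let $(\Gamma,v^\pm,p^\pm,c^\pm)$ be a smooth solution of (1.4)–(1.8) on $[0,T_0]$. Let $l>n/2$ be an integer, $M=(l+2)^2+1$, and $N\ge2M+3$ an integer. Then there are functions $(v_A,c_A)$, depending on $\varepsilon$, with the following property. If $\operatorname{div}v_{0,\varepsilon}=0$ and*
$$\|v_{0,\varepsilon}-v_A(0)\|_{H^l}+\|c_{0,\varepsilon}-c_A(0)\|_{H^{l+1}}\le R\varepsilon^N\tag{1.9}$$
*for some fixed $R$, then for small $\varepsilon$ the strong solution of (1.1)–(1.3) with these initial values exists on $[0,T_0]$, and*
$$\|v_\varepsilon-v_A\|_{L^\infty L^2\cap L^2H^1}+\varepsilon^{1/2}\|c_\varepsilon-c_A\|_{L^\infty L^2}\le C\varepsilon^N,\tag{1.10}$$
$$\|v_\varepsilon-v_A\|_{L^\infty H^l}+\|c_\varepsilon-c_A\|_{L^\infty H^{l+1}}\le C\varepsilon^{N-M}.\tag{1.11}$$
*Moreover, for some $\alpha>0$,*
$$|v_\varepsilon-v^\pm|\le C\varepsilon,\qquad|c_\varepsilon-c^\pm|\le C\big(\varepsilon+e^{-\alpha\operatorname{dist}(x,\Gamma_t)/\varepsilon}\big)\quad\text{in }\Omega^\pm(t).\tag{1.12}$$
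*If $\lambda=0$ and $v^\pm=0$, then $v_A=0$. The theorem thus includes the equation $\partial_tc_\varepsilon=\Delta c_\varepsilon-\varepsilon^{-2}\nabla F(c_\varepsilon)$.*

**Remark 1.2.** The form of $c_A$ is given in (2.4). In particular, $c_\varepsilon$ follows the profile $\theta(\cdot,m)$ across a hypersurface at distance $O(\varepsilon)$ from $\Gamma_t$.

**Remark 1.3.** In Appendix B we verify (A1)–(A3) for the potential of [11], for distance potentials whose nearest pairs are nondegenerate, and for potentials with Grassmannian wells. We also show that a potential with a minimal connection satisfies them after an arbitrarily small perturbation. We do not treat boundaries, variable viscosity, ill-prepared data, or degenerate families of profiles.

The main difficulty is that the linearized operator has two kinds of almost-null modes. Translations of the interface are localized in the layer, whereas motions along the wells extend into the bulk. A direct estimate of their interaction is singular in $\varepsilon$. In [11] this is overcome by explicit cancellations.

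We use instead the idea of Abels and Fei [1]. They do not put the critical displacement $h$ of the interface into the stretched variable. They add it linearly, as $h$ times the normal derivative of the inner expansion *including its correction terms*, and they let the velocity error drive $h$.

We apply this ansatz twice, with $\Phi$ the normal derivative of the entire approximate solution. In the spectral estimate, subtracting a multiple of $\Phi$ removes all interactions with the translation mode at once, because $\Phi$ almost solves the linearized equation. What remains can be estimated without any cancellation. In the coupled problem, subtracting $h\Phi$ removes the singular response to the velocity error. As in [2], we carry out this second step for the linearized system and treat the nonlinear terms afterwards.

Section 2 contains the preliminaries and the spectral estimate. Section 3 provides the approximate solutions and the linear ansatz, and Section 4 proves Theorem 1.1. The matched asymptotics are in Appendix A and the examples in Appendix B.

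## 2. Preliminaries

Constants are independent of $\varepsilon$ and $t$, and $\|\cdot\|$ denotes an $L^2$-norm.

### 2.1 Coordinates

Let $\Gamma_t$ be a smoothly evolving closed hypersurface, parametrized by $X_0(\cdot,t)\colon\Sigma\to\Gamma_t$ over a fixed closed Riemannian manifold $\Sigma$. Let $d$ be the signed distance, positive in $\Omega^+(t)$, and $\Gamma_t(\delta)=\{|d|<\delta\}$. For small $\delta$, the formula $x=X_0(s,t)+r\mathbf n(s,t)$ defines coordinates $r=d$, $s=S(x,t)$ in $\Gamma_t(3\delta)$. We write $dx=J\,dr\,ds$ and $\nabla=\mathbf n\partial_r+\nabla_\tau$.

For a velocity field $v$,
$$\partial_t+v\cdot\nabla-\Delta=-\partial_r^2+b\,\partial_r+\mathcal D_r,\tag{2.1}$$
where
$$b=\partial_td+v\cdot\mathbf n-\Delta d,\qquad\mathcal D_r=\partial_t+(\partial_tS+v\cdot\nabla S)\cdot\nabla_s-\Delta_r.$$
In $\mathcal D_r$ the time derivative is taken at fixed $(r,s)$, and $\Delta_r$ is the Laplace–Beltrami operator of $\{d=r\}$. Equation (1.6) says that $b=0$ on $\Gamma$. We fix a smooth cutoff $\zeta=\zeta(d)$ with values in $[0,1]$, equal to $1$ on $\Gamma_t(\delta)$ and supported in $\Gamma_t(2\delta)$.

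If $w=w^r\mathbf n+w'$ is divergence free, with $w'$ regarded as a vector field on $\Sigma$, then
$$J\partial_rw^r=-\operatorname{div}_s(Jw')-w^r\partial_rJ.\tag{2.2}$$
This lets us trade a normal derivative for a tangential one, as in [1, 4].

**Lemma 2.1.** *If $G\in H_0^1(\Gamma_t(2\delta))$, $w\in H^1$ and $\operatorname{div}w=0$, then*
$$\Big|\int\partial_rG\,(\mathbf n\cdot\partial_rw)\,dx\Big|\le C(\|G\|+\|\nabla_\tau G\|)\|w\|_{H^1}.$$

**Proof.** By density we may assume that $G$ is smooth. Insert (2.2) and integrate by parts in $s$ and $r$. The integral becomes $\iint\big(G\,\partial_r(w^r\partial_rJ)-\nabla_sG\cdot\partial_r(Jw')\big)dr\,ds$. ∎

### 2.2 The Linearized Profile Equation

Fix $\alpha_0>0$ such that the convergence in (A2) has rate $\alpha_0$ and $\alpha_0^2$ is smaller than the nonzero eigenvalues of $\nabla^2F$ on $\mathcal N^\pm$. Put $\alpha=\alpha_0/2$ and $\omega(\rho)=1/\cosh(\alpha_0\rho)$.

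A *layer function* is a function of $\rho$ and of parameters that is smooth on $\rho\ge0$ and on $\rho\le0$ separately, and is $O(e^{-\alpha'|\rho|})$ together with all derivatives for every $\alpha'<\alpha_0$. In formulas involving $\rho$, the sign $\pm$ is the sign of $\rho$.

For $\kappa\in\mathcal K_m$ we write $\kappa^\pm=\kappa(\pm\infty)$. If $\kappa=Z\theta'+\partial_m\theta\,\xi$, then $(\kappa^+,\kappa^-)=\xi$. The Wronskian of $\theta'$ and $\kappa$ is constant and vanishes at infinity, so
$$\theta'\cdot\kappa'=\theta''\cdot\kappa\qquad\text{for all }\kappa\in\mathcal K_m.\tag{2.3}$$
Integrating by parts gives $\int\theta'\cdot\kappa'\,d\rho=0$. Hence $\sigma$ is constant on $\mathcal M$.

Let $A^\pm=\nabla^2F(m^\pm)$, and let $P^\pm$ be the orthogonal projection onto the normal space of $\mathcal N^\pm$ at $m^\pm$. Let $E$ be the Hilbert space with norm
$$\|\phi\|_E^2=\int_{\mathbb R}\big(|\phi'|^2+|P^\pm\phi|^2+\omega|\phi|^2\big)d\rho.$$
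Then $|\phi(\rho)|\le C\langle\rho\rangle^{1/2}\|\phi\|_E$, where $\langle\rho\rangle=1+|\rho|$. We set
$$q_m(\phi)=\int_{\mathbb R}\big(|\phi'|^2+\nabla^2F(\theta)\phi\cdot\phi\big)d\rho,\qquad E^\perp=\Big\{\phi\in E:\int\omega\,\phi\cdot\kappa=0\ \text{ for all }\kappa\in\mathcal K_m\Big\}.$$

**Lemma 2.2.**

1. *There is $\gamma>0$, independent of $m$, such that $q_m(\phi)\ge\gamma\|\phi\|_E^2$ on $E^\perp$.*
2. *Let $f$ be a layer function and $a_0,a_1\in\mathbb R^k$. There is a unique triple consisting of a layer function $\hat\phi$, vectors $\xi^\pm\in T_{m^\pm}\mathcal N^\pm$, and $\kappa\in\mathcal K_m$, such that $\phi=\hat\phi+\xi^\pm$ is $\omega$-orthogonal to $\mathcal K_m$ and*
$$L_m\phi=f+\omega\kappa\ \text{ for }\rho\ne0,\qquad[\phi]=a_0,\qquad[\phi']=a_1.$$
*It depends smoothly on $m$ and on parameters in the data.*

**Proof.** Suppose that $\phi\in E$ and that $L_m\phi$ is a layer function. Then $\phi''-A^\pm\phi$ decays exponentially. Solving this constant coefficient equation shows that $\phi$ is a layer function plus constants $\xi^\pm\in\ker A^\pm=T_{m^\pm}\mathcal N^\pm$. In particular $\phi$ is bounded.

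Every $\phi\in E$ is $o(|\rho|^{1/2})$, so cutting off at $|\rho|\sim R$ and letting $R\to\infty$ shows that $C_0^\infty$ is dense in $E$. Thus $q_m\ge0$ on $E$, and by the first paragraph and (A3) its null space is $\mathcal K_m$. The form $q_m$ differs from the coercive form $\int(|\phi'|^2+A^\pm\phi\cdot\phi+\omega|\phi|^2)$ by a compact form. It is therefore coercive on $E^\perp$.

For nearby values of $m$, the spaces $E$ are identified by multiplication with orthogonal matrices close to $I$ that are constant for $\pm\rho\ge1$. The forms and the constraints then vary continuously. Compactness of $\mathcal M$ gives a uniform $\gamma$.

For the second part, subtract a compactly supported piecewise smooth function to remove the jumps. Choose $\kappa$ so that $f+\omega\kappa$ is orthogonal to $\mathcal K_m$, apply the Lax–Milgram lemma on $E^\perp$, and normalize by an element of $\mathcal K_m$. The first paragraph gives the asymptotics. For zero data, testing with $\kappa$ gives $\kappa=0$, and then $\phi=0$.

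For each $\alpha'<\alpha_0$, the problem thus defines a bounded bijection between spaces of piecewise $C^2$ and $C^0$ functions with weight $e^{\alpha'|\rho|}$, augmented by finite-dimensional factors. This bijection is smooth in $m$, and hence so is its inverse. Higher derivatives in $\rho$ are obtained from the equation. ∎

### 2.3 Functions of Layer Type

We call a family $(v_A,c_A)\in C^4(\mathbb T^n\times[0,T_0])$ with $\operatorname{div}v_A=0$ *of layer type* if the following holds. There are evolving hypersurfaces $\Gamma^\varepsilon$ and maps $m=m_\varepsilon\colon\Gamma^\varepsilon\to\mathcal M$, smooth in $\varepsilon\in[0,\varepsilon_0]$. With $d$ the signed distance to $\Gamma^\varepsilon_t$ and $\rho=d/\varepsilon$, we have on $\{\pm d\ge0\}$
$$c_A=c_A^\pm+\zeta\big(\theta(\rho,m)-m^\pm+\varepsilon\hat c_A(\rho,s,t)\big),\qquad v_A=v_A^\pm+\varepsilon\zeta\,\hat v_A(\rho,s,t),\tag{2.4}$$
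up to errors $O(\varepsilon^4)$ in $C^4$. Here $c_A^\pm,v_A^\pm$ are smooth and $\hat c_A,\hat v_A$ are layer functions, all uniformly in $\varepsilon$. Moreover,
$$\operatorname{dist}(c_A^\pm,\mathcal N^\pm)\le C\varepsilon^2,\qquad|c_A^\pm-m^\pm|+|b|\le C\varepsilon\ \text{ on }\Gamma^\varepsilon,\tag{2.5}$$
and (1.3) holds up to an error that is bounded in $C^1$.

This property is preserved when $\delta$ is decreased. Until the end of Section 4, coordinates refer to $\Gamma^\varepsilon$, and $b$ and $\mathcal D_r$ are formed with $v_A$. We define
$$\Phi=\zeta\,\partial_rc_A,\qquad\mathcal L=\partial_t+v_A\cdot\nabla-\Delta+\varepsilon^{-2}\nabla^2F(c_A),$$
$$b_1=\partial_rb|_{r=0},\qquad e_\varepsilon=1+\varepsilon^{-1}e^{-\alpha|\rho|}.$$
The quantities $|r|e_\varepsilon$, $\varepsilon e_\varepsilon$ and $\int e_\varepsilon\,dr$ are bounded in the tube.

**Lemma 2.3.** *The function $\Phi-\varepsilon^{-1}\zeta\theta'$ is bounded, and so are its derivatives $\nabla_\tau$ and $\varepsilon\partial_r$. Furthermore,*
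$$\big|\big(-\partial_r^2+\varepsilon^{-2}\nabla^2F(c_A)\big)\Phi\big|\le Ce_\varepsilon,\qquad|\mathcal L\Phi+b_1\Phi|\le C.\tag{2.6}$$

**Proof.** The first statement follows from (2.4), as does
$$|\partial_r^i\partial_{s,t}^\beta c_A|\le C\big(1+\varepsilon^{-i}e^{-\alpha'|\rho|}\big)\qquad(i+|\beta|\le4,\ \alpha'<\alpha_0).\tag{2.7}$$
Also $\nabla v_A$ and $\nabla_\tau\nabla v_A$ are bounded. With (2.2) and (2.5) this gives
$$|b|\le C(\varepsilon+|r|),\qquad|\partial_rb|+|\partial_r^2b|\le C.$$
Now differentiate (1.3) in $r$, using (2.1). The commutator $[\partial_r,\mathcal D_r]$ is a tangential operator with bounded coefficients. Therefore
$$\big(-\partial_r^2+\varepsilon^{-2}\nabla^2F(c_A)\big)\partial_rc_A=-b\,\partial_r^2c_A-\mathcal D_r\partial_rc_A-\partial_rb\,\partial_rc_A+O(1).$$
The right-hand side is $O(e_\varepsilon)$, which gives the first bound. Moving the first two terms to the left and using $(\partial_rb-b_1)\partial_rc_A=O(1)$ gives the second. Terms with derivatives of $\zeta$ are $O(1)$. ∎

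### 2.4 Spectral Estimate

Let $(v_A,c_A)$ be of layer type. We first work on one normal line. Fix $(s,t)$ and set
$$q_\varepsilon(\phi)=\int\big(|\phi'|^2+\nabla^2F(c_A(\varepsilon\rho,s,t))\phi\cdot\phi\big)d\rho$$
for $\phi\in H^1(\mathbb R)^k$ supported in $|\varepsilon\rho|\le2\delta$.

**Proposition 2.4.** *Let $\delta$ and then $\varepsilon$ be sufficiently small. Every such $\phi$ can be written as $\phi=Z\theta'+\psi+\phi_2$ with $Z\in\mathbb R$, $\psi\in\mathcal K_m$ and*
$$\varepsilon|\psi|_\infty^2+\int\langle\rho\rangle^{-4}\big(|\phi_2|^2+|\phi_2'|^2\big)d\rho\le C\big(q_\varepsilon(\phi)+C_1\varepsilon^2\|\phi\|^2\big).\tag{2.8}$$
*The constants do not depend on $(s,t)$.*

**Proof.** *Step 1: a frame along the wells.* Let $\pi^\pm$ be the nearest point projections onto $\mathcal N^\pm$. For $\pm r\geq0$ put
$$y(r)=\pi^\pm\big(c_A^\pm(r)+e^{-\alpha_0|\rho|}(m^\pm-c_A^\pm(0))\big).$$
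By (2.5), $y(0\pm)=m^\pm$, $|\partial_ry|\le C$, and
$$c_A=y+\theta-m^\pm+O(\varepsilon e^{-\alpha|\rho|}+\varepsilon^2).$$
Let $P(r)$ be the normal projection at $y(r)$. On each side solve $\partial_rU=[\partial_rP,P]U$ with $U(0)=I$, and extend $U$ by constants for $|r|\geq2\delta$. Then $U$ is orthogonal and uniformly Lipschitz in $r$, and $PU=UP^\pm$.

The difference $\nabla^2F(y+\theta-m^\pm)-\nabla^2F(y)$ equals $\nabla^2F(\theta)-A^\pm$ up to $O(|r||\theta-m^\pm|)$. Moreover, $U^T\nabla^2F(y)U$ has the same kernel as $A^\pm$. Consequently
$$U^T\nabla^2F(c_A)U=\nabla^2F(\theta)+P^\pm B(r)P^\pm+O(\varepsilon e^{-\alpha|\rho|}+\varepsilon^2),\qquad|B(r)|\le C_*|r|,\tag{2.9}$$
where $C_*$ does not depend on $\delta$.

*Step 2: removal of the translation mode.* Let $\Theta(\rho)=\varepsilon\Phi(\varepsilon\rho)$. Lemma 2.3 gives, with norms in $L^2(d\rho)$,
$$\|\Theta\|\le C,\qquad|\Theta-\theta'|+|\Theta'-\theta''|\le C\varepsilon,\qquad\|(-\partial_\rho^2+\nabla^2F(c_A))\Theta\|\le C\varepsilon^2.$$
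Choose $Z$ so that $\phi_1=U^T(\phi-Z\Theta)$ satisfies $\int\omega\,\phi_1\cdot\theta'=0$. This is possible because $\int\omega\,U^T\Theta\cdot\theta'=\int\omega|\theta'|^2+O(\varepsilon)$, and it gives $|Z|+\|\phi_1\|\le C\|\phi\|$. The last bound on $\Theta$ implies
$$q_\varepsilon(\phi)=q_\varepsilon(U\phi_1)+O(\varepsilon^2)\|\phi\|^2.\tag{2.10}$$

*Step 3: the modes along the wells.* Write $\phi_1=\psi+\phi^\perp$ with $\psi\in\mathcal K_m$ and $\phi^\perp\in E^\perp$, and put $Y=\|\phi^\perp\|_E$. Then $q_m(\phi_1)=q_m(\phi^\perp)\ge\gamma Y^2$.

Since $\psi$ is $\omega$-orthogonal to $\theta'$, it is determined by its limits, so $|\psi|_\infty\le C(|\psi^+|+|\psi^-|)$. Average $\psi=\phi_1-\phi^\perp$ over $R\le|\rho|\le2R$ for large $R$. This gives $|\psi|_\infty^2\le C(R^{-1}\|\phi\|^2+RY^2)$. With $R=\vartheta/\varepsilon$ we obtain, for any fixed $\vartheta>0$ and small $\varepsilon$,
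$$\varepsilon|\psi|_\infty^2\le C\vartheta Y^2+C\vartheta^{-1}\varepsilon^2\|\phi\|^2.\tag{2.11}$$

By (2.9) and $|\partial_\rho U|\le C\varepsilon$,
$$q_\varepsilon(U\phi_1)\ge q_m(\phi_1)-C\varepsilon\int\big(|\phi_1'||\phi_1|+e^{-\alpha|\rho|}|\phi_1|^2\big)-C_*\int|\varepsilon\rho||P^\pm\phi_1|^2-C\varepsilon^2\|\phi\|^2.$$
We have $|\psi'|+|P^\pm\psi|\le C|\psi|_\infty e^{-\alpha|\rho|}$ and $|\phi_1|\le C\langle\rho\rangle^{1/2}(|\psi|_\infty+Y)$. Also $|\varepsilon\rho|\le2\delta$ on the support of $\phi_1$. Together with (2.10) this yields
$$q_\varepsilon(\phi)\ge(\gamma-4C_*\delta-C\varepsilon)Y^2-C\varepsilon Y\|\phi\|-C\varepsilon|\psi|_\infty^2-C\varepsilon^2\|\phi\|^2.$$
Choose $\delta\le\gamma/(8C_*)$, apply Young's inequality, and use (2.11) with small $\vartheta$. For large $C_1$ we get
$$Y^2+\varepsilon|\psi|_\infty^2+\varepsilon^2\|\phi\|^2\le C\big(q_\varepsilon(\phi)+C_1\varepsilon^2\|\phi\|^2\big).$$
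Finally, set $\phi_2=Z(\Theta-\theta')+(U-I)\psi+U\phi^\perp$. It satisfies
$$|\phi_2|+|\phi_2'|\le C\langle\rho\rangle(\varepsilon\|\phi\|+\varepsilon|\psi|_\infty+Y)+|(\phi^\perp)'|,$$
and (2.8) follows. ∎

We fix such a $\delta$ and define, for $u\in H^1(\mathbb T^n)^k$,
$$\mathcal Q(u)=\int_{\mathbb T^n}\big(|\nabla u|^2+\varepsilon^{-2}\nabla^2F(c_A)u\cdot u+C_0|u|^2\big)dx.$$

**Theorem 2.5.** *For large $C_0$ and small $\varepsilon$,*
$$\|u\|^2+\varepsilon^2\|\nabla u\|^2+\|\zeta\nabla_\tau u\|^2+\big\|\zeta(\theta'\cdot\partial_ru-\varepsilon^{-1}\theta''\cdot u)\big\|^2\le C\mathcal Q(u).\tag{2.12}$$
*If $f(\rho,s,t)$ is a layer function, uniformly in $\varepsilon$, with $\int f\cdot\theta'\,d\rho=0$, then*
$$\Big|\varepsilon^{-1}\int\zeta\,g(s)\,f\cdot u\,dx\Big|\le C\|g\|_{L^2(\Sigma)}\mathcal Q(u)^{1/2}.\tag{2.13}$$

**Proof.** Take smooth functions $\chi_1,\chi_2$ of $d$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ in $\Gamma_t(\delta)$ and $\chi_1$ is supported in $\Gamma_t(2\delta)$. Then
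$$|\nabla u|^2=|\nabla(\chi_1u)|^2+|\nabla(\chi_2u)|^2+O(|u|^2).$$
On the support of $\chi_2$ we have $\nabla^2F(c_A)\ge-C\varepsilon^2$, by (2.5).

Put $\tilde u=J^{1/2}\chi_1u$ and $\phi_s(\rho)=\tilde u(\varepsilon\rho,s)$. An integration by parts gives
$$\int|\partial_r(\chi_1u)|^2J\,dr=\int\big(|\partial_r\tilde u|^2+O(|\tilde u|^2)\big)dr.$$
For large $C_0$ it follows that
$$\mathcal Q(u)\ge\|u\|^2+\|\zeta\nabla_\tau u\|^2+\varepsilon^{-1}\int_\Sigma\big(q_\varepsilon(\phi_s)+C_1\varepsilon^2\|\phi_s\|^2\big)ds,$$
and the last integrand is nonnegative by (2.8). Since $\nabla^2F(c_A)$ is bounded, we also have $\varepsilon^2\|\nabla u\|^2\le\varepsilon^2\mathcal Q(u)+C\|u\|^2$.

Decompose $\phi_s$ by Proposition 2.4. By (2.3),
$$\int|\theta'\cdot\partial_r\tilde u-\varepsilon^{-1}\theta''\cdot\tilde u|^2dr=\varepsilon^{-1}\int|\theta'\cdot\phi_2'-\theta''\cdot\phi_2|^2d\rho,$$
and (2.8) bounds the right-hand side. Passing from $\tilde u$ to $u$ produces an error $O(|u|)$ in $\Gamma_t(\delta)$. Outside this set $\theta'$ and $\theta''$ are exponentially small. This proves (2.12).

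For (2.13) we use
$$\varepsilon^{-1}\int f\cdot\tilde u\,dr=\int f\cdot(\psi+\phi_2)\,d\rho,$$
together with (2.8) and the Cauchy–Schwarz inequality in $s$. We have $\zeta Ju=J(0,s,t)^{1/2}\tilde u+O(|r||u|)$, and $\varepsilon^{-1}|r||f|$ is bounded. The remaining error is therefore at most $C\|g\|\|u\|$. ∎

## 3. Construction of the Approximate Solutions

The first aim of this section is the following result.

**Theorem 3.1.** *Let a smooth solution of (1.4)–(1.8) and an integer $N\ge4$ be given. There are a family $(v_A,c_A)$ of layer type and a pressure $p_A$ that satisfy (1.1) and (1.3) up to errors $R_1,R_2$ with*
$$\|R_1\|_{C^N}+\|R_2\|_{C^N}\le C\varepsilon^N.$$
*The derivatives of $(v_A,c_A)$ of order $j\le N+2$ are continuous and $O(\varepsilon^{-j})$. The objects $\Gamma^\varepsilon$, $v_A^\pm$, $c_A^\pm$, $m_\varepsilon$ differ from those of the limit solution by $O(\varepsilon)$. If $\lambda=0$ and $v^\pm=0$, then $v_A=0$.*

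The construction has three steps.

1. To any interface and any bulk fields that satisfy the constraint $(c^+,c^-)\in\mathcal M$ we attach a formal expansion. It solves the equations up to a list of defects, whose leading terms are the limit equations (Section A.1).
2. We perturb the limit solution so that the defects vanish to high order (Theorem A.3).
3. We truncate the expansion and smooth it across the interface.

**Proof of Theorem 3.1.** Take the family $\mathcal C_\varepsilon$ of Theorem A.3 with $K$ large. Truncate its expansions (A.1) at order $K+3$, and multiply the layer terms by $\zeta$. By Taylor's formula, the residuals of (1.1)–(1.3) on each side of $\Gamma^\varepsilon$ are $O(\varepsilon^{K-2})$. The same holds for the jumps of $c$, $\partial_rc$, $v$ and the normal stress $\mathbf T\mathbf n$. Each derivative costs at most a factor $\varepsilon^{-1}$.

Call a quantity negligible if it is $O(\varepsilon^{K-K'})$ with $K'$ independent of $K$. By (2.2) the jump of $\partial_rv\cdot\mathbf n$ is negligible. The stress condition then shows that the jumps of $\partial_rv$ and $p$ are negligible. The equations express $\partial_r^2c$, $\partial_r^2v$ and $\partial_rp$ through lower normal derivatives and tangential derivatives. By induction, the jumps of all derivatives of any fixed order are negligible.

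We remove these jumps up to order $N+4$ by subtracting terms $\zeta\,a_i(s,t)\max(d,0)^i$ with negligible $a_i$. We then apply the Helmholtz projection to the velocity. This projection is bounded on Hölder spaces, so the change is again negligible. For large $K$ all errors are as small as required.

The form (2.4) is that of (A.1). The first bound in (2.5) holds because the coefficient $c_1^\pm$ is tangent to $\mathcal N^\pm$. The other bounds hold because $\mathcal C_\varepsilon$ is smooth in $\varepsilon$ and $\mathcal C_0$ solves (1.6). If $\lambda=0$ and $v^\pm=0$, we normalize $p^\pm=0$, and all velocity and pressure terms in Appendix A can be taken to be zero. ∎

We now add the linear term $h\Phi$. Let $w\in L^2(0,T;H^1)$ be divergence free. Let $h\in H^1(0,T;L^2(\Sigma))\cap L^2(0,T;H^2(\Sigma))$ solve the linear parabolic equation
$$\mathcal D_0h-b_1h=w\cdot\mathbf n|_{\Gamma^\varepsilon},\qquad h(0)=0.\tag{3.1}$$
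The linearized capillary force is described by
$$\mathcal B(u,w)=\varepsilon\int(\nabla c_A\odot\nabla u+\nabla u\odot\nabla c_A):\nabla w\,dx.$$

**Theorem 3.2.** *For almost every $t$,*
$$\mathcal L(h\Phi)-w\cdot\nabla c_A=-2\varepsilon^{-1}\zeta\,\nabla_\Gamma h\cdot\nabla_\Gamma\theta'+g,\qquad\|g\|\le C(\|w\|_{H^1}+\|h\|_{H^2}),\tag{3.2}$$
*where $\nabla_\Gamma$ acts on $\theta'(\rho,m(s,t))$ at fixed $\rho$. Moreover,*
$$|\mathcal B(h\Phi,w)|\le C\|h\|_{H^2}\|w\|_{H^1}.\tag{3.3}$$

**Proof.** Write $|h|_2=|h|+|\nabla_sh|+|\nabla_s^2h|$. By (2.1),
$$\mathcal L(h\Phi)=h\mathcal L\Phi+(\mathcal D_rh)\Phi-2\nabla_\tau h\cdot\nabla_\tau\Phi.$$
Replacing $r$ by $0$ in the coefficients costs $O(|r|e_\varepsilon|h|_2)=O(|h|_2)$. Lemma 2.3 and (3.1) therefore give
$$\mathcal L(h\Phi)=(w\cdot\mathbf n|_{\Gamma^\varepsilon})\Phi-2\varepsilon^{-1}\zeta\nabla_\Gamma h\cdot\nabla_\Gamma\theta'+O(|h|_2).$$
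On the other hand, $w\cdot\nabla c_A=(w\cdot\mathbf n)\Phi+O(|w|)$. Since $|\Phi|\le C/|r|$, Hardy's inequality bounds the $L^2$-norm of $(w\cdot\mathbf n-w\cdot\mathbf n|_{\Gamma^\varepsilon})\Phi$ by $C\|w\|_{H^1}$. This proves (3.2).

Let $\mu(c)=-\Delta c+\varepsilon^{-2}\nabla F(c)$ and $\mu_A=\mu(c_A)$. For divergence free $w$,
$$\int\nabla c\odot\nabla c:\nabla w=\int\mu(c)\cdot(w\cdot\nabla c).$$
Differentiating this identity at $c_A$ in the direction $u$ gives
$$\mathcal B(u,w)=\varepsilon\int\Big(\big(-\Delta u+\varepsilon^{-2}\nabla^2F(c_A)u\big)\cdot(w\cdot\nabla c_A)-u\cdot(w\cdot\nabla\mu_A)\Big)dx.$$
For $u=h\Phi$, commuting $\partial_r$ with $\Delta$ and using (2.7) yields
$$-\Delta u+\varepsilon^{-2}\nabla^2F(c_A)u=h\zeta\,\partial_r\mu_A+O(e_\varepsilon|h|_2).$$
The integrand of $\mathcal B(h\Phi,w)$ is thus
$$\varepsilon h\zeta\big(\partial_r\mu_A\cdot(w\cdot\nabla c_A)-\partial_rc_A\cdot(w\cdot\nabla\mu_A)\big)+O(e_\varepsilon|h|_2|w|).$$
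The normal component of $w$ cancels in the bracket. By (1.3), $\mu_A$ equals $-(\partial_t+v_A\cdot\nabla)c_A$ up to a term bounded in $C^1$. Hence $\varepsilon|\partial_r\mu_A|+|\nabla_\tau\mu_A|\le Ce_\varepsilon$, and the whole integrand is $O(e_\varepsilon|h|_2|w|)$. Now use $\int e_\varepsilon\,dr\le C$ and $\int_\Sigma\sup_r|w|^2ds\le C\|w\|_{H^1}^2$. ∎

## 4. Proof of Main Result

### 4.1 The Linearized System and the Error in the Velocity

The errors $w=v_\varepsilon-v_A$ and $u=c_\varepsilon-c_A$ satisfy $\operatorname{div}w=0$ and
$$\begin{aligned}\partial_tw+v_A\cdot\nabla w+w\cdot\nabla v_A-\nu\Delta w+\nabla q&=-\lambda\varepsilon\operatorname{div}(\nabla c_A\odot\nabla u+\nabla u\odot\nabla c_A)+f_1,\\ \mathcal Lu+w\cdot\nabla c_A&=f_2,\end{aligned}\tag{4.1}$$
where
$$\begin{aligned}f_1&=-\operatorname{div}(w\otimes w+\lambda\varepsilon\nabla u\odot\nabla u)-R_1,\\ f_2&=-w\cdot\nabla u-\varepsilon^{-2}\big(\nabla F(c_A+u)-\nabla F(c_A)-\nabla^2F(c_A)u\big)-R_2.\end{aligned}\tag{4.2}$$
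We first regard $f_1$ and $f_2$ as given.

**Theorem 4.1.** *Every strong solution of (4.1) on $[0,T]$, $T\le T_0$, satisfies*
$$\sup_{[0,T]}\big(\|w\|^2+\varepsilon\|u\|^2\big)+\int_0^T\|w\|_{H^1}^2dt\le C\Big(\|w(0)\|^2+\|u(0)\|^2+\int_0^T\big(\|f_1\|_{H^{-1}}^2+\|f_2\|^2\big)dt\Big).$$

**Proof.** Let $h$ solve (3.1), and put $\bar u=u+h\Phi$.

*Step 1: the displacement.* Test (3.1) with $(1-\Delta_0)h$, and use the trace inequality $\|w\|_{L^2(\Gamma_t^\varepsilon)}^2\le C\|w\|\|w\|_{H^1}$. With the $H^1$-norm of $\Gamma^\varepsilon_t$ and some $\gamma_1>0$, this gives
$$\tfrac d{dt}\|h\|_{H^1}^2+\gamma_1\|h\|_{H^2}^2\le C\big(\|h\|_{H^1}^2+\|w\|\|w\|_{H^1}\big).\tag{4.3}$$

*Step 2: the order parameter.* By (3.2),
$$\mathcal L\bar u=f_2+g-2\varepsilon^{-1}\zeta\nabla_\Gamma h\cdot\nabla_\Gamma\theta'.$$
Since $\sigma$ is constant, $\int\nabla_\Gamma\theta'\cdot\theta'\,d\rho=0$, so (2.13) applies to the last term. Testing with $\bar u$ and using Young's inequality, we obtain
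$$\tfrac d{dt}\|\bar u\|^2+\mathcal Q(\bar u)\le C\big(\|\bar u\|^2+\|\bar u\|\|w\|_{H^1}+\|h\|_{H^2}^2+\|f_2\|^2\big).\tag{4.4}$$

*Step 3: the velocity.* We claim that
$$|\mathcal B(\bar u,w)|\le C\mathcal Q(\bar u)^{1/2}\|w\|_{H^1}.\tag{4.5}$$
Because $\varepsilon\partial_ic_A=\zeta\theta'\mathbf n_i+O(\varepsilon)$,
$$\mathcal B(\bar u,w)=2\int\zeta(\theta'\cdot\partial_r\bar u)(\mathbf n\cdot\partial_rw)\,dx+O\big(\|\zeta\nabla_\tau\bar u\|+\varepsilon\|\nabla\bar u\|\big)\|\nabla w\|.$$
We write
$$2\zeta\theta'\cdot\partial_r\bar u=\partial_r(\zeta\theta'\cdot\bar u)+\zeta(\theta'\cdot\partial_r\bar u-\varepsilon^{-1}\theta''\cdot\bar u)-\zeta'\theta'\cdot\bar u.$$
Lemma 2.1 applies to the first term, with $G=\zeta\theta'\cdot\bar u$. All resulting norms of $\bar u$ are controlled by (2.12). This proves (4.5).

Test the momentum equation with $w$. Since $\nabla v_A$ is bounded, (3.3) and (4.5) give
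$$\tfrac d{dt}\|w\|^2+\nu\|w\|_{H^1}^2\le C\big(\|w\|^2+\mathcal Q(\bar u)+\|h\|_{H^2}^2+\|f_1\|_{H^{-1}}^2\big).\tag{4.6}$$

*Step 4: conclusion.* Add (4.6), $\Lambda$ times (4.4), and $\Lambda^2$ times (4.3). For a large fixed $\Lambda$, the terms $\mathcal Q(\bar u)$ and $\|h\|_{H^2}^2$ on the right are absorbed. Young's inequality then absorbs the factors $\|w\|_{H^1}$. Gronwall's inequality gives the asserted bound with $\|\bar u\|^2+\|h\|_{H^1}^2$ in place of $\varepsilon\|u\|^2$. Finally, $\|u\|\le\|\bar u\|+C\varepsilon^{-1/2}\|h\|$. ∎

### 4.2 Proof of Theorem 1.1

Take $(v_A,c_A)$ from Theorem 3.1. Since $H^l$ is an algebra, a contraction argument gives a unique local solution of (1.1)–(1.3) in $C([0,T];H^l\times H^{l+1})$. It can be continued as long as this norm stays bounded. Set
$$X_j^2=\|w\|_{H^j}^2+\|u\|_{H^{j+1}}^2,\qquad X_*^2=\|w\|^2+\|u\|^2,\qquad Y(t)=\sup_{[0,t]}X_l.$$
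We work on an interval on which $Y\le1$.

By (4.2), $\|f_1\|_{H^{-1}}+\|f_2\|\le C(\varepsilon^N+\varepsilon^{-2}Y^2)$. Theorem 4.1 and (1.9) imply
$$\|w\|_{L^\infty L^2\cap L^2H^1}+\varepsilon^{1/2}\|u\|_{L^\infty L^2}\le C(\varepsilon^N+\varepsilon^{-2}Y^2).\tag{4.7}$$

Next write (4.1) as
$$\partial_tw-\nu\Delta w+\nabla q=G_1,\qquad\partial_tu-\Delta u=G_2.$$
The product and composition estimates in $H^l$, with the derivative bounds of Theorem 3.1, give
$$\|G_1\|_{H^{l-1}}+\|G_2\|_{H^l}\le C(\varepsilon^{-l-2}X_l+\varepsilon^N).$$
The energy estimate in $H^l\times H^{l+1}$ then yields, for some $\gamma_2>0$,
$$\tfrac d{dt}X_l^2+\gamma_2X_{l+1}^2\le C\varepsilon^{-2(l+2)}X_l^2+C\varepsilon^{2N}.$$
By interpolation, $X_l\le CX_{l+1}^{(l+1)/(l+2)}X_*^{1/(l+2)}$. Young's inequality therefore gives
$$\tfrac d{dt}X_l^2\le C\varepsilon^{-2(l+2)^2}X_*^2+C\varepsilon^{2N}.$$
Integrating and inserting (4.7), we arrive at
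$$Y\le C_2\varepsilon^{-M}(\varepsilon^N+\varepsilon^{-2}Y^2).$$

As long as $Y\le2C_2\varepsilon^{N-M}$, the condition $N\ge2M+3$ gives $\varepsilon^{-2}Y^2\le\frac12\varepsilon^N$ for small $\varepsilon$. Hence $Y\le\frac32C_2\varepsilon^{N-M}$. By continuity this bound persists, and the solution exists on $[0,T_0]$.

This proves (1.11), and (4.7) gives (1.10). Finally, (1.12) follows from (1.11), the embedding $H^l\subset L^\infty$, (2.4) and Theorem 3.1. ∎

## Appendix A. Formally Matched Asymptotics

### A.1 The Outer and Inner Expansions

A *configuration* $\mathcal C=(\Gamma,v^\pm,p^\pm,c^\pm)$ consists of a smoothly evolving hypersurface and fields that are smooth up to $\Gamma$. We require that $c^\pm\in\mathcal N^\pm$ and that $m=(c^+,c^-)|_\Gamma\in\mathcal M$. No differential equation is assumed.

On $\{\pm d\ge0\}$ we consider the formal series
$$c=\sum_{j\ge0}\varepsilon^j(c_j^\pm+\hat c_j),\qquad v=v^\pm+\sum_{j\ge1}\varepsilon^j\hat v_j,\qquad p=p^\pm+\sum_{j\ge-1}\varepsilon^j\hat p_j.\tag{A.1}$$
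The $c_j^\pm$ are smooth functions of $(x,t)$. The terms with a hat are layer functions of $(\rho,s,t)$, evaluated at $\rho=d/\varepsilon$. We start with
$$c_0^\pm=c^\pm,\qquad\hat c_0=\theta(\rho,m)-m^\pm,\qquad\hat p_{-1}=-\lambda|\theta'|^2.$$
Put
$$\mathbf T=\nu\nabla v-pI-\lambda\varepsilon\nabla c\odot\nabla c,\qquad\mathcal R_v=\partial_tv+v\cdot\nabla v-\operatorname{div}\mathbf T,$$
$$\mathcal R_c=\varepsilon^2(\partial_t+v\cdot\nabla-\Delta)c+\nabla F(c).$$

Each such expression has an *outer part*, obtained by dropping all terms with a hat. In the remainder we expand all smooth functions of $x$ in powers of $r=\varepsilon\rho$. This gives the *layer part*, a series whose coefficients are layer functions.

**Lemma A.1.** *The coefficients in (A.1) can be chosen so that:*

- *(a) the outer part of $\mathcal R_c$ is tangent to $\mathcal N^\pm$ at $c^\pm$;*
- *(b) the layer part of $\mathcal R_c$ is $\omega\sum_{j\ge1}\varepsilon^j\kappa_j$ with $\kappa_j\in\mathcal K_m$;*
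- *(c) $[c]=[\partial_rc]=0$;*
- *(d) the layer parts of $\mathcal R_v$ and $\operatorname{div}v$ vanish.*

*If $\mathcal C$ depends smoothly on parameters, so do all coefficients.*

**Proof.** The conditions hold at leading order. Suppose that $c_i^\pm,\hat c_i,\hat v_i,\hat p_{i-1}$ are known for $i<j$.

The coefficient of $\varepsilon^j$ in the outer part of $\mathcal R_c$ is $\nabla^2F(c^\pm)c_j^\pm$ plus known terms. So (a) determines the normal component $\eta_j^\pm$ of $c_j^\pm$. In particular $\eta_1^\pm=0$.

Let $\xi_j^\pm$ be the still unknown tangential component of $c_j^\pm$ on $\Gamma$, and put $\phi=\hat c_j+\xi_j^\pm$. At order $j$, conditions (b) and (c) read
$$L_m\phi=f_j-(\nabla^2F(\theta)-A^\pm)\eta_j^\pm|_\Gamma+\omega\kappa_j,\qquad[\phi]=-[\eta_j^\pm],\qquad[\phi']=-[\partial_rc_{j-1}^\pm].$$
Here $f_j$ is a known layer function, since the velocity enters $\mathcal R_c$ with at least one factor $\varepsilon$. Lemma 2.2 gives $\hat c_j$, $\xi_j^\pm$ and $\kappa_j$. We set $c_j^\pm=\eta_j^\pm+\zeta\,\Pi^\pm\xi_j^\pm(S,t)$, where $\Pi^\pm$ is the projection onto $T_{c^\pm}\mathcal N^\pm$.

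At order $j$, the layer parts of $\varepsilon\operatorname{div}v$ and $\varepsilon^2\mathcal R_v$ are $\hat v_j'\cdot\mathbf n$ and $-\nu\hat v_j''+\hat p_{j-1}'\mathbf n$, plus layer functions that are now known. We solve for $\hat v_j$ and $\hat p_{j-1}$ by integrating from $\pm\infty$ on each half-line. All these operations preserve smooth dependence on parameters. ∎

The failure of (A.1) to solve the equations is measured by seven series $\mathcal E^i=\sum_{j\geq0}\varepsilon^j\mathcal E_j^i[\mathcal C]$, which we call the *defects*. The first five are
$$\mathcal E^1=\text{outer part of }\mathcal R_v,\qquad\mathcal E^2=\operatorname{div}v^\pm,\qquad\mathcal E^3=[v],$$
$$\mathcal E^4=[\mathbf T]\mathbf n,\qquad\mathcal E^5=\varepsilon^{-2}(\text{outer part of }\mathcal R_c).$$
The defects $\mathcal E^6\in\mathbb R$ and $\mathcal E^7\in T_m\mathcal M$ are defined by requiring, for all $\kappa\in\mathcal K_m$,
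$$\sum_{j\ge1}\varepsilon^{j-1}\int\omega\,\kappa_j\cdot\kappa=\mathcal E^6\int_{\mathbb R}\theta'\cdot\kappa-(\mathcal E^3\cdot\mathbf n)\int_{-\infty}^0\theta'\cdot\kappa-\mathcal E^7\cdot(\kappa^+,\kappa^-).\tag{A.2}$$
The choice $\kappa=\theta'$ determines $\mathcal E^6$, and the other choices then determine $\mathcal E^7$. Conversely, $\sum\varepsilon^{j-1}\kappa_j$ is a linear function of $(\mathcal E^3,\mathcal E^6,\mathcal E^7)$.

We claim that no negative powers of $\varepsilon$ occur and that
$$\begin{aligned}&\mathcal E_0^1=\partial_tv^\pm+v^\pm\cdot\nabla v^\pm-\nu\Delta v^\pm+\nabla p^\pm,\qquad\mathcal E_0^2=\operatorname{div}v^\pm,\qquad\mathcal E_0^3=[v^\pm],\\&\mathcal E_0^4=[\nu\partial_{\mathbf n}v^\pm-p^\pm\mathbf n]+\lambda\sigma H\mathbf n,\qquad\mathcal E_0^5=\Pi^\pm(\partial_t+v^\pm\cdot\nabla-\Delta)c^\pm,\\&\mathcal E_0^6=-V+v^+\cdot\mathbf n+H,\qquad\mathcal E_0^7=\Pi_{T_m\mathcal M}(\partial_{\mathbf n}c^+,-\partial_{\mathbf n}c^-).\end{aligned}\tag{A.3}$$
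The first three formulas are immediate.

*The defect $\mathcal E^4$.* The layer part of $\mathbf T$ is $\varepsilon^{-1}\mathbf T_{-1}+\mathbf T_0+\dots$, where $\mathbf T_{-1}=\lambda|\theta'|^2(I-\mathbf n\otimes\mathbf n)$. Thus $\mathbf T_{-1}\mathbf n=0$. The layer part of the inertial terms is $O(1)$, so (d) gives
$$\partial_\rho(\mathbf T_0\mathbf n)+\operatorname{div}_\Gamma\mathbf T_{-1}=0.$$
Integrating over both half-lines, we find $[\mathbf T_0\mathbf n]=\lambda\sigma\operatorname{div}_\Gamma(I-\mathbf n\otimes\mathbf n)=\lambda\sigma H\mathbf n$.

*The defect $\mathcal E^5$.* Since $c_1^\pm$ is tangent, the outer part of $\mathcal R_c$ starts at order $\varepsilon^2$. By (a), its coefficient at that order is the stated expression plus $\frac12\Pi^\pm\nabla^3F(c^\pm)(c_1^\pm,c_1^\pm)$. This term vanishes, because $\nabla^3F$ vanishes on triples of tangent vectors. To see this, differentiate the identity $\nabla^2F(a,a')=0$ for tangent fields $a,a'$ along $\mathcal N^\pm$.

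*The defects $\mathcal E^6$ and $\mathcal E^7$.* By (c), the function $\tilde c_1=(\rho\,\partial_rc^\pm+c_1^\pm)|_\Gamma+\hat c_1$ is $C^1$ on $\mathbb R$. By (b) and (2.1),
$$L_m\tilde c_1+b^\pm\theta'=\omega\kappa_1,\qquad b^\pm=-V+v^\pm\cdot\mathbf n+H.$$
Testing with $\kappa\in\mathcal K_m$ gives
$$\int\omega\,\kappa_1\cdot\kappa=\int b^\pm\theta'\cdot\kappa-\big(\partial_{\mathbf n}c^+\cdot\kappa^+-\partial_{\mathbf n}c^-\cdot\kappa^-\big).$$
Comparison with (A.2) completes the proof of (A.3).

In particular, $\mathcal E_0[\mathcal C]=0$ if and only if $\mathcal C$ solves (1.4)–(1.8). Finally, apply the divergence theorem to truncations of $v$ and use (d). This gives, for every $j$ and $t$,
$$\int_{\Omega^+\cup\Omega^-}\mathcal E_j^2\,dx+\int_{\Gamma_t}\mathcal E_j^3\cdot\mathbf n=0.\tag{A.4}$$

### A.2 The Linearized Limit System

Let $\mathcal C_0$ be the given solution of (1.4)–(1.8). Conditions (1.4)–(1.5) imply $[\partial_{\mathbf n}v^\pm]=0$. Vary $(v^\pm,p^\pm)$ by $(w^\pm,q^\pm)$ and displace $\Gamma$ by $h\mathbf n$. The linearizations of $\mathcal E_0^1,\dots,\mathcal E_0^4$ and $\mathcal E_0^6$ are then the left-hand sides of
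$$\begin{aligned}\partial_tw^\pm+v^\pm\cdot\nabla w^\pm+w^\pm\cdot\nabla v^\pm-\nu\Delta w^\pm+\nabla q^\pm&=g_1,&\operatorname{div}w^\pm&=g_2,\\ [\nu\partial_{\mathbf n}w^\pm-q^\pm\mathbf n]+\mathcal A_2h&=g_4,&[w^\pm]&=g_3,\\ -\partial_th+\Delta_\Gamma h+\mathcal A_1h+w^+\cdot\mathbf n&=g_6.\end{aligned}\tag{A.5}$$
Here $\mathcal A_i$ is a tangential differential operator of order at most $i$ with smooth coefficients. The bulk equations do not contain $h$, because $\mathcal E_0^1[\mathcal C_0]$ and $\mathcal E_0^2[\mathcal C_0]$ vanish identically.

Now vary only $c^\pm$, by tangent fields $\xi^\pm$. The linearizations of $\mathcal E_0^5$ and $\mathcal E_0^7$ lead to
$$\begin{aligned}&\Pi^\pm(\partial_t-\Delta)\xi^\pm+\mathcal A_1'\xi^\pm=g_5&&\text{in }\Omega^\pm,\\&(\xi^+,\xi^-)\in T_m\mathcal M,\qquad\Pi_{T_m\mathcal M}(\partial_{\mathbf n}\xi^+,-\partial_{\mathbf n}\xi^-)+\mathcal A_0'(\xi^+,\xi^-)=g_7&&\text{on }\Gamma,\end{aligned}\tag{A.6}$$
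where $\mathcal A_i'$ has order at most $i$.

**Lemma A.2.** *Let the data be smooth, with $g_5$ tangent to $\mathcal N^\pm$, $g_7\in T_m\mathcal M$, and $\int g_2+\int_{\Gamma_t}g_3\cdot\mathbf n=0$. Then (A.5) and (A.6) have solutions that are smooth up to $\Gamma$ on $[0,T_0]$. No initial values are prescribed.*

**Proof.** In (A.5), first remove $g_3$ by subtracting a smooth extension. The remaining divergence has mean zero. We remove it by subtracting the gradient of the solution of a Poisson equation on $\mathbb T^n$. This gradient is continuous and piecewise smooth.

As in the appendix of [1], we extend the configuration and the coefficients to $[-\tau,T_0]$, and extend the data so that they vanish near $t=-\tau$. We then solve with zero initial values, so all compatibility conditions hold. We also make $\Gamma_t$ independent of $t$ by a smooth family of diffeomorphisms. For $w$ we use the Piola transform, which preserves $\operatorname{div}w=0$.

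Test the equation for $h$ with functions $(1-\Delta_\Gamma)\eta$. Then (A.5) becomes a variational evolution equation on
$$H^1_\sigma(\mathbb T^n)\times H^2(\Sigma)\subset L^2_\sigma(\mathbb T^n)\times H^1(\Sigma),$$
where $\sigma$ indicates divergence free fields. Its inner products and forms are smooth in $t$. The coupling terms are bounded by $C\|h\|_{H^2}\|w\|^{1/2}\|w\|_{H^1}^{1/2}$, so Gårding's inequality holds. Lions' theorem [19], applied also to the time derivatives of the equation, gives a solution that is $C^\infty$ in time with values in $H^1_\sigma\times H^2$.

Suppose that $w$ is smooth in time with values in piecewise $H^j$, $j\ge1$. Elliptic regularity on $\Sigma$ gives the same for $h$ in $H^{j+3/2}$. The stress data are then in $H^{j-1/2}$. Regularity for the stationary Stokes transmission problem [5] gives $(w,q)$ in piecewise $H^{j+1}\times H^j$. By induction the solution is smooth.

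For (A.6), reflect $r\mapsto-r$ on the minus side near $\Gamma$. Choose local orthonormal frames of $T\mathcal N^+\oplus T\mathcal N^-$ whose first vectors span $T_m\mathcal M$ on $\Gamma$. At a point of $\Gamma$, the principal part then consists of uncoupled heat equations. The first components carry Neumann conditions and the others Dirichlet conditions. The problem is therefore parabolic and satisfies the complementing condition. Such problems have smooth solutions for smooth compatible data [15, Chapter VII]. ∎

### A.3 Determination of the Higher Order Terms

**Theorem A.3.** *For every $K$ there are configurations $\mathcal C_\varepsilon$, smooth in $\varepsilon\in[0,\varepsilon_0]$ and equal to $\mathcal C_0$ at $\varepsilon=0$, such that*
$$\sum_{i=0}^K\varepsilon^i\mathcal E_i[\mathcal C_\varepsilon]=O(\varepsilon^{K+1})$$
*together with all derivatives in $(x,t)$.*

**Proof.** We compare functions on different domains by a smooth family of diffeomorphisms that is the identity at $\varepsilon=0$. For the constant family $\mathcal C_\varepsilon=\mathcal C_0$ the sum is $O(\varepsilon)$.

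Suppose that the sum equals $\varepsilon^je+O(\varepsilon^{j+1})$ for some $1\le j\le K$. Then $e^5$ is tangent to $\mathcal N^\pm$ along $\mathcal C_0$, and $e^7\in T_m\mathcal M$. By (A.4), $(e^2,e^3)$ satisfies the integral condition of Lemma A.2.

A smooth change of $\mathcal C_\varepsilon$ of order $\varepsilon^j$ alters the terms with $i\ge1$ by $O(\varepsilon^{j+1})$. It alters the term with $i=0$ by $\varepsilon^j$ times the linearization at $\mathcal C_0$, up to $O(\varepsilon^{j+1})$. We make two such changes.

First solve (A.5) with $g_i=-e^i$. Move the interface by the map $x\mapsto x+\varepsilon^j\zeta h\mathbf n$, and transport $c^\pm$ with this map, which preserves the constraints. Extend the velocity and pressure smoothly across the interface, and add $\varepsilon^j(w^\pm,q^\pm)$. By (A.3), the new leading coefficient $\tilde e$ has only the components $\tilde e^5$ and $\tilde e^7$.

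Next solve (A.6) with $g_i=-\tilde e^i$, and replace $c^\pm$ by $\pi^\pm(c^\pm+\varepsilon^j\xi^\pm)$. Since $(\xi^+,\xi^-)\in T_m\mathcal M$ and $j\ge1$, the new pair of traces lies within $O(\varepsilon^{j+1})$ of $\mathcal M$. We restore the constraint by adding an extension of the difference to the nearest point of $\mathcal M$ and applying $\pi^\pm$ again. This changes $c^\pm$ by $O(\varepsilon^{j+1})$.

The other components of $\mathcal E_0$ do not involve $c^\pm$. Hence the sum is now $O(\varepsilon^{j+1})$, and the theorem follows by induction. ∎

## Appendix B. Examples of Potentials

We use the following elementary fact. Suppose that a scalar operator $-\partial_\rho^2+Q$, with $Q$ converging exponentially at $\pm\infty$, has a bounded positive null function. Then it is nonnegative, and this function spans its bounded null functions.

**Orthogonal matrices.** Let $F(A)=\frac14|AA^T-I|^2$ on square matrices, as in [11]. The profiles are the images of $\theta=\operatorname{diag}(\tau,1,\dots,1)$, $\tau=\tanh(\rho/\sqrt2)$, under left and right rotations. On a matrix $B$, with $i,j\ge2$, the operator $L_m$ splits as follows.

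| Component | Potential $Q$ | Bounded null function |
|---|---|---|
| $B_{11}$ | $3\tau^2-1$ | $\tau'$ |
| $B_{1j}\pm B_{j1}$ | $\tau^2\pm\tau$ | $1\mp\tau$ |
| $B_{ij}-B_{ji}$ | $0$ | $1$ |
| $B_{ij}+B_{ji}$ | $2$ | none |

These null functions come from translations and rotations, so (A3) holds.

**Grassmannians.** Let $F(A)=\operatorname{tr}W(A)$ on symmetric matrices. Here $W\geq0$ is any smooth function that vanishes exactly at $\pm1$, with $W''(\pm1)>0$. Let $\mathcal N^\pm$ be the conjugacy classes of $\operatorname{diag}(\pm1,I_a,-I_b)$. The profiles are the conjugates of $\operatorname{diag}(\tau,I_a,-I_b)$, where $\tau''=W'(\tau)$ and $\tau(\pm\infty)=\pm1$.

The Hessian of $F$ multiplies each matrix entry by a divided difference of $W'$. The resulting potentials are $W''(\tau)$, $W'(\tau)/(\tau\mp1)$, $0$ and $W''(\pm1)$. The first three have the positive null functions $\tau'$, $1\mp\tau$ and $1$, and the last has no bounded null function. These come from translations and conjugations, so (A3) holds.

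**Distance potentials.** Let $F=f(\operatorname{dist}(\cdot,\mathcal N^+\cup\mathcal N^-)^2)$, as in [17, 20]. Assume that $f(0)=0<f'(0)$, that $f>0$ on $(0,\infty)$, and that $F$ is constant outside a thin tubular neighborhood of the wells. Let $\mathcal M$ be a component of the set of nearest pairs. Assume that it is a submanifold whose tangent space is the null space of the Hessian of $|m^+-m^-|$ on $\mathcal N^+\times\mathcal N^-$.

The profiles are the segments $\theta=m^-+\tau(\rho)e$, $|e|=1$, and they are minimal [17]. Hence $L_m\ge0$. The component of $L_m$ along $e$ is scalar, with null function $\tau'$.

Near $\mathcal N^-$ the transverse part splits into scalar equations. Their potentials are $\tau''/\tau$ in the normal directions and $-k_i\tau''/(1-k_i\tau)$ in the principal directions, where $k_i$ are the principal curvatures with respect to $e$. The solutions bounded at $-\infty$ are $\tau$ and $1-k_i\tau$. These are the variations of the segment through segments normal to $\mathcal N^-$. The same holds near $\mathcal N^+$, and in between both $\tau$ and the solutions are affine in $\rho$.

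A bounded transverse null function is therefore a variation through segments that are, to first order, normal to both wells. Its limits lie in the null space of the Hessian, which is $T_m\mathcal M$. This gives (A3).

**Perturbation of a general potential.** Let $F$ satisfy (A1) and be positive away from the wells. Let $\theta$ be a minimal connection that converges exponentially. It is an embedded curve with $\theta'\ne0$. Choose a smooth $G\ge0$, supported near $\theta(0)$, that vanishes on this curve and equals the squared distance from it in a smaller neighborhood of $\theta(0)$. For every $\eta>0$, the curve $\theta$ is still a minimal connection for $F+\eta G$.

If $\kappa$ is a bounded null function of the new operator, then
$$q_m(\kappa)+\eta\int\nabla^2G(\theta)\kappa\cdot\kappa\,d\rho=0.$$
Both terms are nonnegative, so $\kappa=a(\rho)\theta'$ near $\rho=0$. The Wronskian identity (2.3) holds for every bounded null function and gives $a'=0$. By uniqueness for the differential equation, $\kappa$ is a multiple of $\theta'$. Thus $F+\eta G$ satisfies (A1)–(A3), with $\mathcal M$ a single point.
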